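\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ainf}{\mathsf{A}_\infty}
\newcommand{\Tinf}{\mathsf{T}_\infty}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spaces uniformly homeomorphic to $c_0$]{Summable Szlenk index and the Banach spaces uniformly homeomorphic to $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

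\begin{abstract}
We prove that a real Banach space is uniformly homeomorphic, or coarse Lipschitz equivalent, to $c_0$ if and only if it has summable Szlenk index and its dual is isomorphic to $\ell_1$. The homeomorphism and its inverse can be given moduli of continuity arbitrarily close to Lipschitz. In particular, $c_0$ is not determined by its uniform structure. We also show that the separable spaces with summable Szlenk index (property $\mathsf A_\infty$) are exactly the subspaces of the spaces uniformly homeomorphic to $c_0$. It follows that asymptotic uniform flattenability (property $\mathsf T_\infty$) is not stable under uniform homeomorphisms, which settles the case left open by Causey, Fovelle and Lancien.
\end{abstract}

\maketitle

\section{Introduction}

A uniform homeomorphism between two Banach spaces is a bijection which is uniformly continuous in both directions. It is in particular a coarse Lipschitz equivalence (definitions are given in Section 2). Ribe showed that such a map preserves the local structure of a space \cite{Ribe76}, but not always its isomorphism class \cite{Ribe84}. This raised the question of which classical spaces are determined by their uniform structure. Johnson, Lindenstrauss and Schechtman \cite{JLS} proved that $\ell_p$ is, for $1<p<\infty$, and that a $C(K)$ space uniformly homeomorphic to $c_0$ is isomorphic to $c_0$. The general case of $c_0$ remained open. Godefroy, Kalton and Lancien proved that $c_0$ is determined by its Lipschitz structure \cite{GKL00}, and that a space uniformly homeomorphic to $c_0$ has summable Szlenk index and a dual isomorphic to $\ell_1$ \cite{GKL01}. Argyros, Gasparis and Motakis \cite{AGM} later built a space which has these two properties and does not contain $c_0$. Their example left the non-linear question undecided. We refer to \cite{BL} and \cite{BaL} for the background.

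\smallskip
The question belongs to the study of the asymptotic smoothness classes $\mathsf T_p\subset\mathsf A_p\subset\mathsf N_p\subset\mathsf P_p$, $1<p\le\infty$. Causey, Fovelle and Lancien \cite{CFL}, extending \cite{GKL01}, showed that $\mathsf A_p$, $\mathsf N_p$ and $\mathsf P_p$ are all stable under coarse Lipschitz equivalences. Kalton \cite{K13} had shown that $\mathsf T_p$ is not when $p<\infty$. The remaining class $\Tinf$, whose separable members are the isomorphs of subspaces of $c_0$, is the subject of the problem closing Section 6 of \cite{CFL}. More recently, Sar\i\ \cite{Sari} found a coarse Lipschitz embedding of $c_0$ into a separable dual, and separable spaces which are Lipschitz equivalent but not isomorphic were announced in \cite{OAI1,OAI2}. These works do not provide a new space uniformly homeomorphic to $c_0$.

\smallskip
In this article we describe all such spaces: the two necessary conditions of \cite{GKL01} turn out to be sufficient.

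\begin{thmAlfa}\label{A}
Let $X$ be a real Banach space. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has summable Szlenk index and $X^*$ is isomorphic to $\ell_1$.
\item For every non-increasing function $\lambda:(0,\infty)\to[1,\infty)$ with $\lim_{t\to0}\lambda(t)=\infty$, there is a bijection $f:X\to c_0$ such that the moduli of continuity of $f$ and $f^{-1}$ are $O(t\lambda(t))$ as $t\to0$.
\item $X$ is uniformly homeomorphic to $c_0$.
\item $X$ is coarse Lipschitz equivalent to $c_0$.
\end{enumerate}
\end{thmAlfa}

The new implication is $(i)\Rightarrow(ii)$. Statement $(ii)$ is optimal, because a bounded $\lambda$ forces $X$ to be isomorphic to $c_0$ by \cite{GKL00}.

\smallskip
Section 2 contains the definitions and the known results that we use. In Section 3 we prove our basic estimate. A vector is cut at the places where the norm of its tail crosses given levels, a different operator is applied to each piece, and the result is averaged over the levels. Asymptotic $c_0$ estimates make this procedure nearly Lipschitz. Cut-offs governed by tails go back at least to Aharoni \cite{Ah}. As a first application, we construct uniformly continuous sections for some quotient maps.

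\smallskip
In Section 4 the same estimate is used to produce a vector field. Its flow shows that a smooth deformation of an asymptotic $c_0$ finite-dimensional decomposition does not change the uniform structure of the space it spans. In Section 5 we embed any space with such a decomposition into a space that can be deformed to $c_0$. The construction uses the method of Bourgain and Delbaen \cite{BD}, and the idea of coding decompositions of norming functionals is borrowed from Freeman, Odell and Schlumprecht \cite{FOS}. With an embedding theorem of Causey \cite{Cau}, this gives a converse to the stability of $\Ainf$.

\begin{thmAlfa}\label{B}
A separable real Banach space has summable Szlenk index if and only if it is isomorphic to a subspace of a space uniformly homeomorphic to $c_0$.
\end{thmAlfa}

Theorem \ref{A} is proved in Section 6. There we combine uniformly continuous sections with Pe\l czy\'nski's decomposition method, in the spirit of Kalton's work \cite{K12,K13}. Section 7 is devoted to examples and questions. In particular, we answer the problem from \cite{CFL}.

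\begin{thmAlfa}\label{C}
There is a Banach space which is uniformly homeomorphic to $c_0$ and has no subspace isomorphic to $c_0$. The class $\Tinf$ is not stable under uniform homeomorphisms.
\end{thmAlfa}

\section{The properties}

Scalars are real, subspaces are closed, and operators are bounded and linear. We write $X\cong Y$ for linear isomorphism, $B_X$ for the closed unit ball, and FDD for finite-dimensional decomposition. For standard facts on $\ell_1$ and $c_0$ we refer to \cite{LT}.

\subsection{Non-linear equivalences}
The modulus of continuity of a map $f$ between subsets of Banach spaces is
\[\omega_f(t)=\sup\{\|f(x)-f(y)\|:\|x-y\|\le t\}.\]
The map is \emph{coarse Lipschitz} if $\omega_f(t)\le At+A$ for some $A$ and all $t$. Two Banach spaces are \emph{coarse Lipschitz equivalent} if there are coarse Lipschitz maps $f:X\to Y$ and $g:Y\to X$ such that $g\circ f$ and $f\circ g$ are at bounded distance from the identity maps. A uniformly continuous map on a Banach space is coarse Lipschitz.

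\begin{definition}
A \emph{gauge} is a non-increasing function $\lambda:(0,\infty)\to[1,\infty)$ with $\lim_{t\to0}\lambda(t)=\infty$. We write $X\approx Y$ if, for every gauge $\lambda$, there is a bijection $f:X\to Y$ with $\omega_f(t)+\omega_{f^{-1}}(t)=O(t\lambda(t))$ as $t\to0$.
\end{definition}

The minimum of a gauge and $1+\log^+(1/t)$ is a gauge. So it is enough to consider gauges with $\lim_{t\to0}t\lambda(t)=0$, and $X\approx Y$ implies that $X$ and $Y$ are uniformly homeomorphic. For such a gauge, a map with $\omega_f(t)\le Kt\lambda(t)$ on a dense subset extends to the whole space, and the extension satisfies the same bound with $2K$.

\begin{lemma}\label{calculus}
The relation $\approx$ is an equivalence relation. If $X\approx Y$, then $c_0(X)\approx c_0(Y)$, and $X\oplus Z\approx Y\oplus Z$ for every Banach space $Z$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a gauge with $t\lambda(t)\to0$ and put $\mu=\sqrt\lambda$. If $K\ge1$ and both $\omega_f(t)$ and $\omega_g(t)$ are at most $Kt\mu(t)$ for small $t$, then for small $t$,
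\[\omega_{g\circ f}(t)\le K^2t\mu(t)\,\mu(Kt\mu(t))\le K^2t\lambda(t).\]
This gives transitivity. For the other statements, arrange that $f(0)=0$ and apply $f$ coordinatewise.
\end{proof}

\subsection{Summable Szlenk index}
Consider the following game of length $k$ on a Banach space $X$. At turn $j$, Player I names a weak neighborhood $O_j$ of $0$ and Player II answers with $x_j\in O_j\cap B_X$. The space $X$ belongs to $\Ainf$ if there is a constant $c$ such that, for every $k$, Player I has a strategy ensuring $\|\sum_{j=1}^kx_j\|\le c$. This is equivalent to the summability of the Szlenk index (see \cite{Cau} and \cite{CFL}), and it is the only description that we need. The class $\Ainf$ passes to subspaces, quotients and isomorphs, and its separable members have separable duals.

The class $\Tinf$ consists of the spaces with an equivalent asymptotically uniformly flat norm. We only use that a separable space is in $\Tinf$ if and only if it is isomorphic to a subspace of $c_0$ \cite{GKL00}.

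An FDD $(E_n)$ is \emph{asymptotic $c_0$} if there is a constant $C$ such that $\|\sum_{j=1}^kx_j\|\le C\max_j\|x_j\|$ for every $k$ and all successive blocks $x_1,\dots,x_k$ supported in $[k,\infty)$.

\begin{theorem}\label{known}
Let $X$ be a Banach space.
\begin{enumerate}[(i)]
\item If $X$ is coarse Lipschitz equivalent to $c_0$, then $X\in\Ainf$ and $X^*\cong\ell_1$.
\item If $X^*$ has a basis, then $X$ has a shrinking basis.
\item If $X\in\Ainf$ is separable, then $X$ is isomorphic to a subspace of a space with an asymptotic $c_0$ FDD.
\end{enumerate}
\end{theorem}

Statement $(i)$ is proved in \cite{GKL01} for uniform homeomorphisms. A space coarse Lipschitz equivalent to $c_0$ is separable, belongs to $\Ainf$ and is a $\mathcal L_\infty$ space (see \cite[Section 6]{CFL} and \cite{HM}), and an infinite-dimensional $\mathcal L_\infty$ space with separable dual has its dual isomorphic to $\ell_1$ \cite{LS}. Statement $(ii)$ is from \cite{JRZ}. Statement $(iii)$ is \cite[Theorem 1.2]{Cau}; it is used only for Theorem \ref{B}.

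\subsection{Admissible sequences of operators}
A \emph{chain} of length $k$ is a family of pairs of integers $(a_j,b_j)_{j=1}^k$ with $0\le a_1\le b_1\le a_2\le\dots\le b_k$.

\begin{definition}
Let $C\ge1$. A sequence $(L_n)_{n\ge0}$ of operators from $V$ to $U$, with $L_0=0$, is \emph{$C$-admissible} if $\|L_n\|\le C$ for all $n$ and
\[\Big\|\sum_{j=1}^k(L_{b_j}-L_{a_j})v_j\Big\|\le C\max_j\|v_j\|\]
for every chain with $k\le a_1$ and all $v_1,\dots,v_k\in V$. It is \emph{admissible} if this holds for some $C$.

A \emph{resolution} of $V$ is a sequence $(P_n)_{n\ge0}$ of finite rank operators on $V$ with $P_0=0$ and $P_mP_n=P_{\min\{m,n\}}$. We put $V_{00}=\bigcup_nP_nV$, which is not assumed to be dense.
\end{definition}

By convention, subsequences keep the term of index $0$. A subsequence of a $C$-admissible sequence is $C$-admissible. The partial sum projections of an FDD form a resolution, which is admissible exactly when the FDD is asymptotic $c_0$. We shall often use Abel's formula: if $w_i=z_1+\dots+z_i$, then
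\begin{equation}\label{abel}
\sum_{j=1}^kL_{n_j}z_j=L_{n_k}w_k-\sum_{i=1}^{k-1}(L_{n_{i+1}}-L_{n_i})w_i .
\end{equation}

For the projections of a shrinking FDD, the next lemma is a blocking result from \cite{Cau}.

\begin{lemma}\label{select}
Let $U\in\Ainf$ and let $L_n:V\to U$ be finite rank operators with $L_0=0$. If $(L_n^*f)_n$ converges in norm for every $f\in U^*$, then $(L_n)$ has an admissible subsequence.
\end{lemma}

\begin{proof}
The sequence is bounded, so we may assume that $\|L_n\|\le1/2$. For $1\le a<b$, the set $K_{a,b}=(L_b-L_a)B_V\subset B_U$ is totally bounded. Choose a finite $\frac1a$-net $N_{a,b}$ in it. By assumption, every weak neighborhood of $0$ contains $K_{a,b}$ for all large $a$ and all $b>a$.

For each length, fix a strategy of Player I with constant $c$. We choose $0=m_0<m_1<\cdots$ recursively. At step $i$, consider the unfinished plays of the games of length at most $i$ in which Player I has followed these strategies and Player II has only used vectors from $\bigcup_{1\le a<b<i}N_{m_a,m_b}$. There are finitely many. Choose $m_i$ so that each of the neighborhoods named next by Player I contains $K_{a,b}$ whenever $m_i\le a<b$.

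If $k\le a_1<b_1<a_2<\dots<b_k$, then any vectors $x_j\in N_{m_{a_j},m_{b_j}}$ form a legal play of the game of length $k$. Hence $\|\sum_jy_j\|\le c+1$ for all $y_j\in K_{m_{a_j},m_{b_j}}$. For a general chain with $k\le a_1$, discard the pairs with $a_j=b_j$ and split the others according to parity. This shows that $(L_{m_n})$ is $2(c+1)$-admissible.
\end{proof}

\section{Non-linear summation}

\subsection{The basic estimate}
For each gauge $\mu$, fix numbers $\eps_1>\eps_2>\cdots$ tending to $0$ and integers $0=m_0<m_1<\cdots$ such that
\[\mu(\eps_i)\ge(i+1)^2\quad\text{and}\quad m_i\ge 2i/\eps_i\qquad(i\ge1).\]
We call $(L_{m_n})_n$ the \emph{$\mu$-subsequence} of $(L_n)_n$.

\begin{lemma}\label{long}
Let $(L_n)$ be the $\mu$-subsequence of a $C$-admissible sequence, and let $r,\eta>0$. For every chain of length $k\le2r/\eta$ with terms in $\{0\}\cup(r,\infty)$,
\[\Big\|\sum_{j=1}^k(L_{b_j}-L_{a_j})v_j\Big\|\le3C\sqrt{\mu(\eta)}\,\max_j\|v_j\|.\]
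\end{lemma}

\begin{proof}
Assume that $\max_j\|v_j\|\le1$ and discard the pairs with $a_j=b_j$, so that the $a_j$ are distinct. Let $i\ge1$ be minimal with $\eps_i\le\eta$. Then $i\le\sqrt{\mu(\eta)}$: this is trivial if $i=1$, and otherwise $\mu(\eta)\ge\mu(\eps_{i-1})\ge i^2$. At most $i$ pairs have $a_j<i$, and each contributes at most $2C$. The remaining pairs satisfy $a_j>r$ and $m_{a_j}\ge2a_j/\eps_{a_j}\ge2r/\eta\ge k$. So together they contribute at most $C$.
\end{proof}

Let $(P_n)$ be a resolution of $V$ with $\|P_n\|\le C$, where $C\ge1$. For $v\in V_{00}$, $n\ge0$ and $t>0$, define
\begin{gather*}
\tau_n(v)=\sup_{m\ge n}\|v-P_mv\|,\qquad R(v)=\tau_0(v),\\
\sigma_n(v)=\min\big\{R(v),\max\{\tau_n(v),2R(v)-n\}\big\},\\
n_v(t)=\min\{n\ge0:\sigma_n(v)\le t\}.
\end{gather*}
The term $2R(v)-n$ is there to prevent a large vector from being cut early. The sequence $(\sigma_n(v))_n$ is non-increasing, eventually zero, and $\sigma_n(v)\ge\tau_n(v)$. Each $\tau_n$ is a seminorm bounded by $2C\|\cdot\|$, so each $\sigma_n$ is $4C$-Lipschitz. Thus $n_v$ is a non-increasing function with finitely many values, and the following properties hold.
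\begin{enumerate}[(a)]
\item $n_v(t)=0$ if $t\ge R(v)$, and $n_v(t)>R(v)$ if $t<R(v)$.
\item $\|v-P_mv\|\le t$ for all $m\ge n_v(t)$.
\item If $P_Nv=v$ and $N\ge2R(v)$, then $n_v(t)\le N$ for all $t>0$.
\item If $\eta\ge4C\|v-v'\|$, then $n_v(t+\eta)\le n_{v'}(t)$ for all $t>0$.
\end{enumerate}
Moreover,
\begin{equation}\label{unity}
\frac1{\log2}\int_0^\infty\big(P_{n_v(t)}-P_{n_v(2t)}\big)v\,\frac{dt}t=v.
\end{equation}
Indeed, the integral over $(\eps,\infty)$ equals $\int_\eps^{2\eps}P_{n_v(t)}v\,\frac{dt}{t}$, and $P_{n_v(t)}v=v$ for small $t$.

Given operators $L_n:V\to U$ with $L_n=L_nP_n$, we define $\Phi:V_{00}\to U$ by
\begin{equation}\label{Phi}
\Phi(v)=\frac1{\log2}\int_0^\infty L_{n_v(t)}\big(v-P_{n_v(2t)}v\big)\,\frac{dt}t .
\end{equation}

\begin{proposition}\label{key}
Assume that $(P_n)$ and $(L_n)$ are the $\mu$-subsequences of two $C$-admissible sequences. There is a constant $K$, depending only on $C$, such that
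\[\|\Phi(v)\|\le K\|v\|\quad(v\in V_{00})\qquad\text{and}\qquad\omega_\Phi(\delta)\le K\delta\mu(\delta)\quad(\delta>0).\]
\end{proposition}

\begin{proof}
By (a) and (b), the integrand in \eqref{Phi}, including the factor $1/t$, has norm at most $2C$ and vanishes for $t\ge R(v)$. So $\|\Phi(v)\|\le2CR(v)/\log2$, which gives the first estimate.

Let $\|v-v'\|\le\delta$. Put $h=v-v'$, $\eta=4C\delta$, $n=n_v$, $n'=n_{v'}$ and $r=\min\{R(v),R(v')\}$. Both $R(v)$ and $R(v')$ are at most $r+\eta$. If $r\le\eta$, the previous bound applied to $v$ and $v'$ is enough. So assume that $r>\eta$. By (a), the functions $n$ and $n'$ vanish on $[2r,\infty)$ and take their values in $\{0\}\cup(r,\infty)$.

The interval $(0,\eta)$ contributes at most $4C\eta$ to the norm of $(\log 2)(\Phi(v)-\Phi(v'))$. The rest of this difference is $S_1+S_2+S_3$, where
\begin{align*}
S_1&=\int_\eta^{2r}\big(L_{n(t)}-L_{n'(t)}\big)y(t)\,dt,& y(t)&=\tfrac1t\big(v-P_{n(2t)}v\big),\\
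S_2&=\int_\eta^{2r}L_{n'(t)}z(t)\,dt,& z(t)&=\tfrac1t\big(P_{n'(2t)}-P_{n(2t)}\big)v,\\
S_3&=\int_\eta^{2r}L_{n'(t)}x(t)\,\frac{dt}t,& x(t)&=\big(P_{n'(t)}-P_{n'(2t)}\big)h.
\end{align*}
For $S_3$ we used that $L_n=L_nP_n$. By (b) and (d), $\|y(t)\|\le2$ and $\|z(t)\|\le(4t+\eta)/t\le5$ for $t\ge\eta$.

Let $a(t)=\min\{n(t),n'(t)\}$ and $b(t)=\max\{n(t),n'(t)\}$. By (d) and its symmetric version, $b(t')\le a(t)$ whenever $t'\ge t+\eta$. Let $t_1>\dots>t_k$ be points of $[\eta,2r)$ at mutual distance at least $\eta$. Then $k\le2r/\eta$, and Lemma \ref{long} applies to the three chains
\[(a(t_j),b(t_j))_j,\qquad(a(2t_j),b(2t_j))_j,\qquad(n'(t_j),n'(t_{j+1}))_{j<k}\]
and to their subchains. Write $\Lambda=\sqrt{\mu(\eta)}$. The first chain gives
\begin{equation}\label{s1}
\Big\|\sum_j\big(L_{n(t_j)}-L_{n'(t_j)}\big)y(t_j)\Big\|\le6C\Lambda.
\end{equation}
The third chain and \eqref{abel} give, for arbitrary vectors $z_j$,
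\begin{equation}\label{abel2}
\Big\|\sum_jL_{n'(t_j)}z_j\Big\|\le4C\Lambda\max_i\Big\|\sum_{j\le i}z_j\Big\|.
\end{equation}
Since $z(t)=(P_{b(2t)}-P_{a(2t)})z(t)$, the second chain shows that the partial sums of the $z(t_j)$ have norm at most $15C\Lambda$. Hence
\begin{equation}\label{s2}
\Big\|\sum_jL_{n'(t_j)}z(t_j)\Big\|\le60C^2\Lambda^2.
\end{equation}
Now take for $(t_j)$ the points of $(u+\eta\mathbb Z)\cap[\eta,2r)$, and integrate \eqref{s1} and \eqref{s2} over $u\in[0,\eta)$. We obtain
\[\|S_1\|\le6C\Lambda\eta\quad\text{and}\quad\|S_2\|\le60C^2\Lambda^2\eta.\]

For $S_3$, let $u\in[\eta,2\eta)$ and take for $(t_j)$ the points of $\{u,2u,4u,\dots\}$ lying in $[\eta,2r)$. The partial sums telescope: $\sum_{j\le i}x(t_j)=P_{n'(t_i)}h$. So \eqref{abel2} gives $\|\sum_jL_{n'(t_j)}x(t_j)\|\le4C^2\Lambda\delta$. Integrating against $du/u$ yields $\|S_3\|\le4C^2\Lambda\delta\log2$.

Since $1\le\Lambda\le\Lambda^2=\mu(\eta)\le\mu(\delta)$, the proof is complete.
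\end{proof}

\subsection{Uniformly continuous sections}
Our first application will be needed only in Section 6.

\begin{theorem}\label{split}
Let $U$ and $V$ be Banach spaces with shrinking FDDs, with $U\in\Ainf$. Let $q:U\to V$ be a surjective operator such that $q^*$ has a bounded linear left inverse. Then $U\approx\ker q\oplus V$.
\end{theorem}

\begin{proof}
Let $(Q_m)$ and $(P_n)$ be the partial sum projections of the FDDs of $U$ and $V$. Let $\pi:U^*\to V^*$ be an operator with $\pi q^*=I$. Since $Q_m$ has finite rank, there is a finite rank operator $T_m:V\to U$ with $T_m^*=\pi Q_m^*$. As $(Q_m)$ is shrinking, $T_m^*f\to\pi f$ in norm for every $f\in U^*$. In particular, $qT_mv\to v$ weakly for every $v\in V$.

Fix $n\ge1$. We apply Mazur's theorem to the images of a basis of $P_nV$. It provides convex combinations $T_n'$ of $\{T_m:m\ge n\}$ for which $\|(I-qT_n')P_n\|$ is as small as we wish. Lifting finitely many vectors through $q$, we can therefore find such a $T'_n$ and a finite rank operator $E_n=E_nP_n:V\to U$ with
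\[qE_n=(I-qT_n')P_n\quad\text{and}\quad\|E_n\|\le1/n.\]
Put $L_n=T_n'P_n+E_n$ and $L_0=0$. Then $L_n=L_nP_n$ and $qL_n=P_n$. As $(P_n)$ is shrinking, $L_n^*f\to\pi f$ in norm for every $f\in U^*$. By Lemma \ref{select}, after passing to a subsequence, $(L_n)$ is admissible, and so is $(P_n)=(qL_n)$.

Let $\mu$ be a gauge with $t\mu(t)\to0$. Pass to the $\mu$-subsequences and define $\Phi$ by \eqref{Phi}. By Proposition \ref{key}, $\Phi$ extends to $V$ with $\omega_\Phi(t)=O(t\mu(t))$. By \eqref{unity}, $q\circ\Phi$ is the identity. Thus $u\mapsto(u-\Phi(qu),qu)$ is a bijection from $U$ onto $\ker q\oplus V$, with inverse $(x,v)\mapsto x+\Phi(v)$. Both maps have the required moduli.
\end{proof}

\section{Deformations}

In this section a dot denotes the derivative with respect to the parameter $s$.

\begin{theorem}\label{deform}
Let $W$ be a Banach space and, for each $s\in[0,1]$, let $(P_n^s)_n$ be a $C$-admissible resolution of $W$. Assume that for every $n$,
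\begin{enumerate}[(i)]
\item the kernel of $P_n^s$ does not depend on $s$;
\item $s\mapsto P_n^s$ is continuously differentiable for the operator norm, and $\|\dot P_n^s\|\le C$.
\end{enumerate}
Let $X_s$ be the closure of $W_{00}^s=\bigcup_nP_n^sW$. Then $X_0\approx X_1$.
\end{theorem}

For a single smooth family of projections, the ranges can be carried onto each other by solving a linear differential equation; see \cite[Chapter II]{Kato}. Here we must follow all the ranges at once, and we do so with a non-linear equation.

We omit the superscript $s$ when it is fixed. By $(i)$, $\dot P_n$ vanishes on $\ker P_n$. For $n\le N$ we can differentiate the relation $P_NP_n=P_n$. This gives
\begin{equation}\label{ident}
\dot P_n=\dot P_nP_n,\qquad(I-P_N)\dot P_n=\dot P_NP_n\quad(n\le N),\qquad P_n\dot P_n=0,
\end{equation}
where the last identity follows from the first two with $N=n$.

\begin{lemma}\label{derivative}
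For each $s$, the sequence $(\dot P_n^s)_n$ is $4C^3$-admissible.
\end{lemma}

\begin{proof}
Take a chain with $k\le a_1$ and vectors $v_j\in B_W$. Put $\Pi_j=P_{b_j}-P_{a_j}$. Differentiating $\Pi_j^2=\Pi_j$ and using $\dot P_{a_j}\Pi_j=\dot P_{a_j}P_{a_j}\Pi_j=0$, we get
\[\sum_j\dot\Pi_jv_j=\sum_j\Pi_j(\dot\Pi_jv_j)+\sum_j\dot P_{b_j}\Pi_jv_j.\]
The first sum on the right has norm at most $2C^2$. For the second, let $w_i=\sum_{j\le i}\Pi_jv_j$, so that $\|w_i\|\le C$ and $P_{b_i}w_i=w_i$. By \eqref{ident},
\[(\dot P_{b_{i+1}}-\dot P_{b_i})w_i=-P_{b_{i+1}}\dot P_{b_i}w_i=-(P_{b_{i+1}}-P_{b_i})\dot P_{b_i}w_i.\]
So \eqref{abel} shows that the second sum equals
\[\dot P_{b_k}w_k+\sum_{i<k}(P_{b_{i+1}}-P_{b_i})\dot P_{b_i}w_i,\]
whose norm is at most $C^2+C^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Let $\lambda$ be a gauge with $t\lambda(t)\to0$, and let $\mu=1+\sqrt{\log\lambda}$. Replace each $(P_n^s)_n$ by its $\mu$-subsequence. This affects neither the hypotheses nor the spaces $W^s_{00}$. Let $\Phi_s:W_{00}^s\to W$ be given by \eqref{Phi} for the resolution $(P_n^s)$ and the operators $L_n=\dot P_n^s$. We write $R_s$ for the corresponding function $R$. By Lemma \ref{derivative}, Proposition \ref{key} applies with a constant $K$ independent of $s$.

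The essential property of $\Phi_s$ is that
\begin{equation}\label{tangent}
(I-P_N^s)\Phi_s(v)=\dot P_N^sv\qquad\text{if }P_N^sv=v\text{ and }N\ge2R_s(v).
\end{equation}
Indeed, $n_v(t)\le N$ for all $t$ by (c). So \eqref{ident} and \eqref{unity} give
\[(I-P_N)\Phi_s(v)=\frac1{\log2}\int_0^\infty\dot P_N\big(P_{n_v(t)}-P_{n_v(2t)}\big)v\,\frac{dt}t=\dot P_Nv.\]

Call \emph{trajectory} a continuously differentiable curve $v:[0,1]\to W$ such that $v(s)\in W_{00}^s$ and $\dot v(s)=\Phi_s(v(s))$ for all $s$.

\smallskip
We first show that, given $s_0\in\{0,1\}$ and $v_0\in W_{00}^{s_0}$, there is a trajectory with $v(s_0)=v_0$. Choose $N$ such that $P_N^{s_0}v_0=v_0$ and $N\ge4C^3e^{C^2K}\|v_0\|$. In the finite-dimensional space $P_N^0W$, consider the problem
\[\dot w=P_N^0\Phi_s(P_N^sw),\qquad w(s_0)=P_N^0v_0.\]
The right-hand side is continuous in $(s,w)$. To see this, note that the numbers $\sigma_n(P_N^sw)$, computed for $(P_n^s)$, depend continuously on $(s,w)$. Hence, along a convergent sequence of pairs $(s,w)$, the integrands in \eqref{Phi} converge for all but finitely many $t$. They are uniformly bounded and supported in a common bounded interval, so dominated convergence applies.

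The right-hand side also has norm at most $C^2K\|w\|$. By Peano's theorem and Gronwall's inequality, there is a solution on $[0,1]$, and $\|w(s)\|\le Ce^{C^2K}\|v_0\|$. Put $v(s)=P_N^sw(s)$. Then
\[2R_s(v(s))\le4C\|v(s)\|\le N.\]
By $(i)$ we have $P_N^sP_N^0=P_N^s$. Therefore $v(s_0)=v_0$ and, by \eqref{ident} and \eqref{tangent},
\[\dot v=\dot P_N^sw+P_N^s\dot w=\dot P_N^sv+P_N^s\Phi_s(v)=\Phi_s(v).\]

\smallskip
Next, let $v$ and $v'$ be trajectories with $\|v(s_0)-v'(s_0)\|\le t$, where $t>0$. Put $D(s)=\max\{t,\|v(s)-v'(s)\|\}$. Proposition \ref{key} gives
\[\|\dot v(s)-\dot v'(s)\|\le KD(s)\mu(D(s))\le K\mu(t)D(s).\]
Thus $D(s)\le t+K\mu(t)\big|\int_{s_0}^sD\big|$. By Gronwall's inequality, for all $s\in[0,1]$,
\begin{equation}\label{stab}
\|v(s)-v'(s)\|\le te^{K\mu(t)}\le e^{K+K^2/4}\,t\lambda(t).
\end{equation}
Letting $t\to0$, we see that a trajectory is determined by either of its endpoints. So $F:v(0)\mapsto v(1)$ is a bijection from $W_{00}^0$ onto $W_{00}^1$. By \eqref{stab}, both $F$ and $F^{-1}$ have modulus $O(t\lambda(t))$. Their continuous extensions are mutually inverse maps between $X_0$ and $X_1$, with the same estimate.
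\end{proof}

\section{A Bourgain--Delbaen embedding}

\begin{theorem}\label{embed}
Every infinite-dimensional Banach space $Z$ with an asymptotic $c_0$ FDD is isomorphic to a subspace of a Banach space $U$ such that $U\approx c_0$.
\end{theorem}

\subsection{The index set}
Let $(Q_n)$ be the partial sum projections of the FDD. After renorming, we may assume that $\|Q_b-Q_a\|\le1$ for all $a\le b$. For $f\in Z^*$ and an interval of integers $I=(a,b]$, put $f_I=(Q_b-Q_a)^*f$.

Suppose that $(Q_n)$ is $C$-admissible and fix an integer $D\ge C+1$. We replace $(Q_n)$ by its subsequence $(Q_{4Dn})$. Then, for non-empty successive intervals $I_1<\dots<I_k$ of positive integers,
\begin{equation}\label{dual}
\sum_{j=1}^k\|f_{I_j}\|\le D\|f\|\qquad\text{whenever }k\le4D\min I_1.
\end{equation}
Indeed, $I_1$ contributes at most $\|f\|$. The other intervals correspond to a chain of the original sequence that starts at $4D\min I_1$ or later. By duality, they contribute at most $C\|f\|$.

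For $n\ge1$, choose a discrete additive subgroup $G_n$ of the finite-dimensional space $(Q_n-Q_{n-1})^*Z^*$ which is $2^{-n-2}$-dense in that space. Let $\Gamma$ be the set of non-zero $f\in B_{Z^*}$ that are finite sums of elements of the groups $G_n$. For $f\in\Gamma$, let $\alpha(f)$ and $\beta(f)$ be the smallest and the largest $n$ with $f_{\{n\}}\ne0$. The sets
\[\Gamma_n=\{f\in\Gamma:\beta(f)\le n\}\]
are finite, and $\Gamma_0=\varnothing$.

If $z=Q_nz\neq0$, there is $f=f_{(0,n]}$ with $\|f\|\le3/4$ and $f(z)=\frac34\|z\|$. Rounding its components moves it by at most $1/4$, and gives $g\in\Gamma$ with $g(z)\ge\|z\|/2$. Therefore
\[J:Z\to\ell_\infty(\Gamma),\qquad Jz=(f(z))_{f\in\Gamma},\]
is an isomorphic embedding. In particular, $\Gamma$ is countably infinite. Put $M=2D$.

\begin{lemma}\label{decomp}
Each $f\in\Gamma$ can be written as
\[f=\sum_{i=1}^pr_ig_i+f_{\{\beta(f)\}},\]
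with $p\ge0$, $r_i>0$ and $g_i\in\Gamma$, in such a way that
\begin{enumerate}[(i)]
\item the intervals $[\alpha(g_i),\beta(g_i)]$ are disjoint and contained in $[\alpha(f),\beta(f))$;
\item $\sum_ir_i\le M$;
\item $r_i\le1/(2\alpha(f))$ whenever $\alpha(g_i)<\beta(g_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\alpha(f)$. Partition $[m,\beta(f))$ into the least possible number of intervals $I_1<\dots<I_p$ such that each $I_i$ is a singleton or satisfies $\|f_{I_i}\|\le1/(2m)$. By minimality, $\|f_{I_i\cup I_{i+1}}\|>1/(2m)$. If $p\ge4Dm$, the intervals $I_{2i-1}\cup I_{2i}$, $1\le i\le2Dm$, would contradict \eqref{dual}. So $p<4Dm$, and \eqref{dual} yields $\sum_i\|f_{I_i}\|\le D$.

Discard the intervals with $f_{I_i}=0$. For the others, let $N_i\ge1$ be the integer part of $1/\|f_{I_i}\|$, and put $r_i=1/N_i$ and $g_i=N_if_{I_i}$. Then $g_i\in\Gamma$ and $r_i\le2\|f_{I_i}\|$. If $I_i$ is not a singleton, then $N_i\ge2m$.
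\end{proof}

We fix one such decomposition for each $f\in\Gamma$.

\subsection{The projections}
Let $(e_f)_{f\in\Gamma}$ be the canonical basis of $\ell_1(\Gamma)$. For $s\in[0,1]$ and $n\ge0$, define $\pi_n^se_f\in\ell_1(\Gamma_n)$ by induction on $\beta(f)$:
\begin{equation}\label{pi}
\pi_n^se_f=\begin{cases}e_f&\text{if }\beta(f)\le n,\\ s\sum_ir_i\,\pi_n^se_{g_i}&\text{if }\beta(f)>n.\end{cases}
\end{equation}
Induction on $\beta(f)$ shows that $\pi_n^se_f=0$ if $n<\alpha(f)$, and that $\pi_m^s\pi_n^se_f=\pi^s_{\min\{m,n\}}e_f$.

\begin{lemma}\label{bounded}
Each $\pi_n^s$ extends to a projection of $\ell_1(\Gamma)$ onto $\ell_1(\Gamma_n)$. The map $s\mapsto\pi_n^s$ is continuously differentiable for the operator norm, $\|\pi_n^s\|\le2M$ and $\|\dot\pi_n^s\|\le4M$.
\end{lemma}

\begin{proof}
Fix $n$ and write the polynomial $\pi_n^se_f$ as $\sum_ls^l\xi_l(f)$. If $\beta(f)\le n$, it is the constant $e_f$. If $\beta(f)>n$, we claim that $\xi_0(f)=0$ and $\|\xi_l(f)\|\le2^{1-l}M$ for $l\ge1$.

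At most one index $i_0$ satisfies $\alpha(g_{i_0})\le n<\beta(g_{i_0})$, and in that case $r_{i_0}\le1/2$. By \eqref{pi},
\[\pi_n^se_f=s\sum_{\beta(g_i)\le n}r_ie_{g_i}+s\,r_{i_0}\pi_n^se_{g_{i_0}},\]
where the last term is omitted if there is no such index. So $\|\xi_1(f)\|\le M$ and $\xi_l(f)=r_{i_0}\xi_{l-1}(g_{i_0})$ for $l\ge2$. The claim follows by induction on $\beta(f)$.

Hence $\|\pi_n^se_f\|\le2M$ for all $f$, and $\pi_n^s=\sum_ls^lA_l$ for operators with $\|A_l\|\le2^{1-l}M$. Finally, $\sum_ll\,2^{1-l}M=4M$.
\end{proof}

\begin{lemma}\label{schreier}
For every $s\in[0,1]$, every chain with $k\le a_1$ and every $f\in\Gamma$,
\[\nu(f):=\sum_{j=1}^k\big\|(\pi^s_{b_j}-\pi^s_{a_j})e_f\big\|\le18M^2.\]
\end{lemma}

\begin{proof}
Let $d_f=e_f-s\sum_ir_ie_{g_i}$. By \eqref{pi}, $\pi_n^sd_f$ equals $d_f$ if $n\ge\beta(f)$, and $0$ otherwise. So $(\pi^s_{b_j}-\pi^s_{a_j})d_f\neq0$ for at most one $j$, and
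\begin{equation}\label{rec}
\nu(f)\le1+M+\sum_ir_i\nu(g_i).
\end{equation}

For $g\in\Gamma$, let $\kappa(g)$ be the number of indices $j$ such that $a_j$ or $b_j$ lies in $[\alpha(g),\beta(g))$. For any other $j$, the vector $(\pi^s_{b_j}-\pi^s_{a_j})e_g$ is $e_g$ if $a_j<\beta(g)\le b_j$, and $0$ otherwise. Hence $\nu(g)\le1+4M\kappa(g)$. By Lemma \ref{decomp}, $\sum_i\kappa(g_i)\le2k$, and $r_i\le1/(2\alpha(f))$ whenever $\kappa(g_i)\ne0$. Therefore \eqref{rec} gives
\begin{equation}\label{late}
\nu(f)\le1+2M+4M\le7M\qquad\text{if }\alpha(f)\ge k.
\end{equation}

We treat the general case by induction on $\beta(f)$. In \eqref{rec}, the terms with $\beta(g_i)\le k$ vanish, because $a_1\ge k$. The terms with $\alpha(g_i)\ge k$ add up to at most $7M^2$, by \eqref{late}. At most one term remains. It satisfies $\alpha(g_i)<k<\beta(g_i)$, so $r_i\le1/2$. Thus
\[\nu(f)\le1+M+7M^2+9M^2\le18M^2.\qedhere\]
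\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $W=\ell_\infty(\Gamma)$ and $P_n^s=(\pi_n^s)^*$. For each $s$ this is a resolution of $W$. The kernel of $P_n^s$ consists of the functions vanishing on $\Gamma_n$, so it does not depend on $s$. For a chain with $k\le a_1$ and vectors $v_j\in B_W$, the coordinate $f$ of $\sum_j(P^s_{b_j}-P^s_{a_j})v_j$ is bounded in absolute value by $\nu(f)$. By Lemmas \ref{bounded} and \ref{schreier}, Theorem \ref{deform} applies with constant $18M^2$. So $X_0\approx X_1$.

The operator $P_n^0$ is the multiplication by the indicator function of $\Gamma_n$. Hence $X_0=c_0(\Gamma)$, which is isometric to $c_0$.

It remains to check that $U=X_1$ contains $JZ$. We claim that
\[\langle\pi_n^1e_f,Jz\rangle=f(Q_nz)\qquad(f\in\Gamma,\ z\in Z).\]
This is clear if $\beta(f)\le n$. If $\beta(f)>n$, then by induction the left-hand side is $\sum_ir_ig_i(Q_nz)$. This equals $f(Q_nz)$, since $f_{\{\beta(f)\}}$ vanishes on $Q_nZ$. Thus $JQ_nz=P_n^1Jz\in X_1$, and we let $n$ tend to infinity.
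\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
A subspace of a space uniformly homeomorphic to $c_0$ belongs to $\Ainf$, by Theorem \ref{known}$(i)$. The converse is trivial in finite dimension, and otherwise follows from Theorems \ref{known}$(iii)$ and \ref{embed}.
\end{proof}

\section{Non-linear classification}

In the next two propositions, $X$ is a space in $\Ainf$ with $X^*\cong\ell_1$. By Theorem \ref{known}$(ii)$, it has a shrinking basis.

\begin{proposition}\label{absorb1}
We have $X\oplus c_0\approx c_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{select}, a blocking of the shrinking basis of $X$ is an asymptotic $c_0$ FDD. By Theorem \ref{embed}, we may assume that $X$ is a subspace of a space $U\approx c_0$. By Theorem \ref{known}, $U\in\Ainf$, $U^*\cong\ell_1$, and $U$ has a shrinking basis.

Let $V=U/X$ and let $q:U\to V$ be the quotient map. The restriction map $U^*\to X^*$ has a bounded linear right inverse, by the lifting property of $\ell_1$. So its kernel $q^*V^*$ is complemented in $U^*$, and $q^*$ has a bounded linear left inverse.

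If $V$ is finite-dimensional, then $U\cong X\oplus V$. Otherwise, $V^*$ is isomorphic to an infinite-dimensional complemented subspace of $\ell_1$, hence to $\ell_1$. Then $V$ has a shrinking basis and Theorem \ref{split} applies. In both cases, $c_0\approx X\oplus V$. Lemma \ref{calculus} now gives
\[c_0\cong c_0(c_0)\approx c_0(X\oplus V)\cong X\oplus c_0(X\oplus V)\approx X\oplus c_0.\qedhere\]
\end{proof}

\begin{proposition}\label{absorb2}
We have $X\approx X\oplus c_0$.
\end{proposition}

\begin{proof}
As $X$ is separable and infinite-dimensional, there is a normalized weak$^*$ null sequence $(f_n)$ in $X^*$. It has no norm convergent subsequence. Fix an isomorphism between $X^*$ and $\ell_1$. Passing to a subsequence, we may assume that $(f_n)$ is uniformly separated and converges coordinatewise in $\ell_1$.

The functionals $g_n=f_{2n}-f_{2n+1}$ are weak$^*$ null, seminormalized and coordinatewise null. After a further extraction, they form a small perturbation of a block basis of $\ell_1$. So they are equivalent to the canonical basis of $\ell_1$ and span a complemented subspace of $X^*$.

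Define $q:X\to c_0$ by $qx=(g_n(x))_n$. Then $q^*$ is an isomorphism onto the closed span of $(g_n)$. Hence $q$ is surjective and $q^*$ has a bounded linear left inverse. By Theorem \ref{split} and Lemma \ref{calculus},
\[X\approx\ker q\oplus c_0\cong\ker q\oplus c_0\oplus c_0\approx X\oplus c_0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Statement $(ii)$ says that $X\approx c_0$. So $(i)\Rightarrow(ii)$ follows from Propositions \ref{absorb1} and \ref{absorb2}. The implications $(ii)\Rightarrow(iii)\Rightarrow(iv)$ were noted in Section 2, and $(iv)\Rightarrow(i)$ is Theorem \ref{known}$(i)$.
\end{proof}

\begin{corollary}
Let $Y$ be a subspace of a Banach space $X$.
\begin{enumerate}[(i)]
\item If $Y$ and $X/Y$ are uniformly homeomorphic to $c_0$, then so is $X$.
\item If $X$ is uniformly homeomorphic to $c_0$ and $Y$ is an infinite-dimensional $\mathcal L_\infty$ space, then $Y$ is uniformly homeomorphic to $c_0$.
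\end{enumerate}
\end{corollary}

\begin{proof}
$(i)$ The lifting property of $\ell_1$ gives $X^*\cong Y^*\oplus(X/Y)^*\cong\ell_1$. Moreover $X\in\Ainf$, because $\Ainf$ is a three-space property \cite[Section 5]{CFL}. So Theorem \ref{A} applies.

$(ii)$ The space $Y$ is in $\Ainf$ and has a separable dual. Hence $Y^*\cong\ell_1$ by \cite{LS}, and Theorem \ref{A} applies again.
\end{proof}

\section{Examples}

\subsection{A space containing Tsirelson's space}
Tsirelson's original space $T^*$ \cite{Tsi} is reflexive, and its canonical basis is asymptotic $c_0$. By Theorem \ref{embed}, it embeds into a space $U$ uniformly homeomorphic to $c_0$. Since $c_0$ has no infinite-dimensional reflexive subspace, $U$ is not isomorphic to a subspace of $c_0$. This already shows that $c_0$ is not determined by its uniform structure. The argument uses neither Theorem \ref{known} nor Section 6.

\subsection{A space without copies of $c_0$}
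Argyros, Gasparis and Motakis \cite{AGM} constructed a Banach space $\mathfrak X_0$ with an asymptotic $c_0$ FDD, whose dual is isomorphic to $\ell_1$, and which contains no isomorphic copy of $c_0$. As observed in \cite{Cau} and \cite[Section 7]{CFL}, it has summable Szlenk index.

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{A}, $\mathfrak X_0$ is uniformly homeomorphic to $c_0$. Every infinite-dimensional subspace of $c_0$ contains a copy of $c_0$, so $\mathfrak X_0$ does not embed into $c_0$. Hence $\mathfrak X_0\notin\Tinf$, whereas $c_0\in\Tinf$.
\end{proof}

\begin{remark}
Together with \cite{GKL00,GKL01,K13,CFL}, this decides the stability under coarse Lipschitz equivalences of all four classes, for every $p\in(1,\infty]$. The classes $\mathsf A_p$, $\mathsf N_p$ and $\mathsf P_p$ are always stable, and $\mathsf T_p$ never is. Theorem \ref{B} measures the failure for $p=\infty$: among separable spaces, $\Ainf$ is the smallest class that contains $c_0$ and is stable under uniform homeomorphisms and passage to subspaces.
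\end{remark}

Our proofs rely on separability and on $c_0$ estimates, and we leave the following questions open.

\begin{problem}
Is every non-separable $\mathcal L_\infty$ space with summable Szlenk index uniformly homeomorphic to a space $c_0(\Gamma)$?
\end{problem}

\begin{problem}
Let $1<p<\infty$. Is every separable space in $\mathsf A_p$ isomorphic to a subspace of a space uniformly homeomorphic to a member of $\mathsf T_p$?
\end{problem}

\end{document}
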